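# An efficient approximation scheme for Minimum Quartet Inconsistency

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Minimum Quartet Inconsistency (MQI), one topology is prescribed for every four of $n$ taxa. The task is to find a phylogenetic tree that violates as few of them as possible. The best known approximation ratio was $O(n^2)$, and whether a constant ratio is possible is a question going back to Jiang, Kearney and Li (2000). We give a deterministic $(1+\varepsilon)$-approximation running in time $2^{\mathrm{poly}(1/\varepsilon)}n^{O(1)}$. The same guarantee holds for dense rooted triplet inconsistency and for median trees under the quartet and triplet distances. The proof uses heavy anchor subtrees resembling the two in a hardness reduction of Lafond and Scornavacca.

## 1. Introduction

Unless stated otherwise, a *tree* is an unrooted binary tree with labelled leaves. Let $V$ be a set of $n\ge4$ labels. A *quartet* is a four-element subset $Q=\{u,v,x,y\}$ of $V$. A tree $T$ on $V$ induces on $Q$ one of the three *topologies* $uv|xy$, $ux|vy$, $uy|vx$, denoted $T|Q$. The *quartet distance* $d(T,U)$ is the number of quartets with $T|Q\ne U|Q$.

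An instance of **MQI** prescribes one topology for every quartet. The goal is a tree that minimizes the number of violated prescriptions. **Dense rooted triplet inconsistency** is the analogous problem for rooted binary trees, with one rooted topology prescribed for every three labels.

### Previous results

MQI is NP-hard [3]. Jiang, Kearney and Li [12] gave an approximation scheme for *maximizing* the number of satisfied quartets. Its additive error $\varepsilon n^4$ gives no ratio for MQI, whose optimum can be much smaller than $n^4$.

To my knowledge, the best ratio known for MQI is $O(n^2)$. Improving it is one of the open problems of Jiang, Kearney and Li [11]; see also [10]. Later work gave exact algorithms for instances with a small optimum $k$. These run in time $O(4^kn+n^4)$ [10], in polynomial time when $k=O(n)$ [18], and, most recently, in time $2^{O(k^{1/4})}+n^{O(1)}$ [16].

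Dense rooted triplet inconsistency is NP-hard, and the best ratio I know of is $n-2$; see [4]. Without density it is hard to approximate within $2^{\log^{1-\varepsilon}n}$ [6].

The *median* problem asks for a tree minimizing the total quartet distance to given binary trees on $V$, or the total triplet distance in the rooted case. It has a 2-approximation [2] and is NP-hard [15].

For linear orders in place of trees, minimization schemes are known for feedback arc set in tournaments [14] and for complete betweenness instances [13].

### New results

**Theorem 1.** For every $\varepsilon\in(0,1]$, each of the following problems has a deterministic $(1+\varepsilon)$-approximation running in time $2^{\mathrm{poly}(1/\varepsilon)}N^{O(1)}$, where $N$ is the input size:

1. Minimum Quartet Inconsistency;
2. dense rooted triplet inconsistency;
3. the quartet median and the triplet median of any number of binary trees.

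These problems are NP-hard and have polynomially bounded integer objectives. Hence none of them has a fully polynomial scheme unless P = NP.

Theorem 1 follows from a statement about arbitrary bounded costs. Suppose each quartet $Q$ assigns a rational cost in $[0,1]$ to each of its three topologies. Write $c_Q(T)$ for the cost of $T|Q$, and put $c(T)=\sum_Qc_Q(T)$.

**Theorem 2.** Given such costs and $\varepsilon\in(0,1]$, one can find deterministically, in time $2^{\mathrm{poly}(1/\varepsilon)}N^{O(1)}$, a tree $T$ such that
$$c(T)\le c(U)+\varepsilon\, d(T,U)\qquad\text{for every tree }U\text{ on }V.$$

Theorem 1 cannot be extended to unresolved topologies.

**Proposition 3.** If the input may also prescribe the unresolved (star) topology, and the output may be non-binary, then MQI has no polynomial-time approximation scheme unless P = NP.

### The idea

Lafond and Scornavacca [15] prove that quartet consensus is NP-hard by placing two huge subtrees $W$ and $Z$ at the ends of a path. Quartets with two leaves in one of these anchors are then fixed. The quartets $wx|yz$, with $w\in W$ and $z\in Z$, dominate the rest. So the problem between the anchors becomes a dense problem of lower arity. Their paper does not consider the approximability of MQI.

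Every tree contains similar anchors at every scale. If we freeze two heavy subtrees of the current tree, the part between them is a dense constraint problem. It can be solved with a small additive error *at its own scale*. Our algorithm does this for every choice of anchors, and also tries moving single leaves, until nothing improves.

The combination of single-element moves with additive approximation is due to Kenyon-Mathieu and Schudy [14], for rankings. Linearizing the cost around a nearby ranking appears in [13], and errors proportional to the distance from the current solution appear in [1]. The main new step is Lemma 9. It splits the comparison of two trees into independent smaller comparisons, with a loss that is superlinear in their normalized distance. A concave potential then sums the losses over all scales without any dependence on $n$.

## 2. Windows and the algorithm

For a set $Y$ of leaves, $T|Y$ is the subtree spanning $Y$ with its degree-two vertices suppressed. To *insert* a leaf on an edge, subdivide the edge and attach the leaf to the new vertex. A *leaf move* deletes one leaf and reinserts it on any edge.

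We use two standard facts [17].

**(F1)** If $T|Y\neq U|Y$ and $y\in Y$, then $T$ and $U$ differ on a quartet $Q$ with $y\in Q\subseteq Y$. Indeed, a tree rooted at $y$ is determined by its rooted triplets.

**(F2)** Three distinct leaves have a *median*, the vertex whose three branches contain one of them each. In the topology on these three leaves and a fourth leaf $v$, the leaf $v$ is paired with the one in its own branch.

A *side* of $T$ is the leaf set of a component obtained by deleting one edge. We regard that component as a rooted subtree.

A **window** of $T$ is a partition $(W,P,Z)$ of $V$ in which $P\neq\emptyset$ and each of $W,Z$ is empty or a side of $T$. The nonempty sets among $W,Z$ are its *anchors*. A tree has $O(n^2)$ windows, and $(\emptyset,V,\emptyset)$ is one of them.

A **rearrangement** of the window is a tree on $V$ in which every anchor is a side carrying the same rooted subtree as in $T$. By *contracting* each anchor to a single leaf, we identify rearrangements with arbitrary trees on $P$ and the anchor leaves.

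For a window, write
$$m=|P|,\quad a=|W|,\quad b=|Z|,\quad A=a+m,\quad B=b+m.$$
Its **capacity** is
$$\mu=m^2AB=m^2ab+m^3(a+b)+m^4. \tag{1}$$
Note that $AB=ab+mn$. The window is **heavy** if each of its anchors has at least $m/3$ leaves.

A quartet is *active* if it has at most one leaf in each anchor. An inactive quartet has the same topology in all rearrangements. The topology of an active quartet can be read off the contracted tree.

An active quartet can be listed as an element of $P\times P\times(P\cup W)\times(P\cup Z)$, with any chosen one or two of its leaves in $P$ listed first. So there are at most $\mu$ active quartets, and any two leaves of $P$ lie together in at most $AB$ of them.

**Lemma 4.** Given a window and $\eta\in(0,1]$, one can find a rearrangement whose cost exceeds the minimum over all rearrangements by at most $\eta\mu$. This takes deterministic time $2^{\mathrm{poly}(1/\eta)}N^{O(1)}$.

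The proof uses standard methods for dense instances and is given in Section 5.

Call $T$ **$\eta$-stable** if both of the following hold:

- no leaf move lowers its cost;
- $c(T)-c(U)\le\eta\mu$ for every window of $T$, of capacity $\mu$, and every rearrangement $U$ of that window.

**Theorem 5.** There is an absolute constant $\kappa\in(0,1)$ with the following property. If $\varepsilon\in(0,1]$ and $T$ is $\kappa\varepsilon^3$-stable, then $c(T)\le c(U)+\varepsilon d(T,U)$ for every tree $U$.

**Proof of Theorem 2 from Lemma 4 and Theorem 5.** Let $M=\lceil2/\varepsilon\rceil$, and round all costs down to multiples of $1/M$. This changes any difference $c(T)-c(U)$ by at most $(\varepsilon/2)d(T,U)$.

Work with the rounded costs and put $\eta=\kappa(\varepsilon/2)^3$. Start from any tree $T$ and repeat:

1. Compute the results of all leaf moves of $T$.
2. For every window of $T$, compute the rearrangement given by Lemma 4.
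3. If one of these trees is cheaper than $T$, replace $T$ by it. Otherwise stop.

Each replacement saves at least $1/M$, so there are at most $Mn^4$ rounds. The final tree is $\eta$-stable. Apply Theorem 5 with $\varepsilon/2$ and add the rounding error. ∎

## 3. Splitting a window

Throughout this section, fix $T$ and a heavy window $(W,P,Z)$. By symmetry assume $a\geq b$, so that $m\le B\le A$. Put
$$\theta=\frac{15}{16},\qquad \Omega=P\times(P\cup W)\times(P\cup Z).$$
Then $|\Omega|=\mu/m$.

A **pivot** is a triple $\tau\in\Omega$ of distinct leaves that includes a leaf of every anchor. Let $V_1,V_2,V_3$ be the leaf sets of the branches of $T$ at the median of $\tau$. Each anchor lies within one branch, and different anchors lie in different branches. The **children** of the window at $\tau$ are the windows
$$(V_j\setminus P,\;V_j\cap P,\;V\setminus V_j)$$
of $T$, for those $j$ with $V_j\cap P\ne\emptyset$. Write $m_j=|V_j\cap P|$, and let $\mu_j$ be the capacity of child $j$.

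A rearrangement *respects* $\tau$ if its branches at the median of $\tau$ also have leaf sets $V_1,V_2,V_3$.

**Lemma 6.** If a rearrangement $\widehat U$ respects $\tau$, then there are rearrangements $U_j$ of the children with
$$c(T)-c(\widehat U)=\sum_j\bigl(c(T)-c(U_j)\bigr),\qquad d(T,\widehat U)=\sum_jd(T,U_j).$$

*Proof.* Obtain $U_j$ from $T$ by replacing its rooted branch on $V_j$ with that of $\widehat U$. A branch that misses $P$ is an anchor and is already the same in both trees.

A quartet with at most two leaves in each $V_j$ has the same topology in all these trees. Any other quartet has at least three leaves in exactly one $V_j$, and its topology depends only on the rooted branch on that set. Summing over quartets gives both identities. ∎

A pivot is **balanced** if all its children are heavy and $\sum_j\mu_j\le\theta\mu$.

**Lemma 7.** If the contracted tree has at least four leaves, then at least $|\Omega|/32$ triples are balanced pivots.

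*Proof.* If $V_j$ contains the anchor $W$, then $\mu_j=m_j^2(a+m_j)B$. The case of $Z$ is symmetric. If $V_j$ contains no anchor, then $\mu_j=m_j^3n$. In every case $\mu_j\le m_j^2AB$. Consequently,
$$m_j\le\theta m\quad\Longrightarrow\quad\mu_j\le\theta\,\frac{m_j}{m}\,\mu. \tag{2}$$
If the conclusion of (2) holds for every child, then $\sum_j\mu_j\le\theta\mu$. Choose $\tau\in\Omega$ uniformly at random.

*No anchors.* Here $m=n\ge4$. Call a side small if it has at most $n/4$ leaves. Two sides are nested, are disjoint, or have union $V$. So the maximal small sides partition $V$, and two independent uniform leaves lie in a common small side with probability at most $1/4$.

Thus, with probability at least $1/4$, no two entries of $\tau$ lie in a common small side. In that event the entries are distinct. Each side $V\setminus V_j$ contains two of them, so it has more than $n/4$ leaves. Hence $m_j<3n/4$, every child is heavy, and (2) applies.

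*One anchor.* Here $Z=\emptyset$, $m\ge3$, and $P$ carries a rooted subtree. A *clade* is the set of leaves below a vertex of this subtree. The clades with more than $\theta m$ leaves form a chain. Let $Y$ be the smallest of them.

With probability $a/A\ge1/4$ we have $\tau=(u,w,u')$ with $w\in W$. Condition on this. The leaves $u,u'$ lie in a common clade of size at most $m/3$ with probability at most $1/3$; this event includes $u=u'$. At least one of them lies outside $Y$ with probability at most $1/8$.

So with probability more than $1/2$ neither event occurs. Then $u\neq u'$, and the smallest clade $X$ containing both satisfies $|X|>m/3$ and $X\subseteq Y$. The two clades immediately below $X$ have at most $\theta m$ leaves each, and their windows have an anchor containing $W$. The remaining child, if present, is $(W,P\setminus X,X)$, with $|P\setminus X|<2m/3$. All children are heavy, and (2) applies. The overall probability is at least $1/8$.

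*Two anchors.* Order $P$ by the position at which each leaf branches off the path from $W$ to $Z$, breaking ties arbitrarily. At least $m/2$ leaves have at most $3m/4$ predecessors and at most $3m/4$ successors.

With probability at least $\frac12\cdot\frac aA\cdot\frac bB\ge\frac1{32}$, the triple $\tau$ consists of such a leaf, a leaf of $W$ and a leaf of $Z$. Every anchor of a child then contains $W$ or $Z$, so all children are heavy. Implication (2) applies to the branches containing $W$ and $Z$.

For the third branch, $a,b\geq m/3$ gives $mn=m(a+b+m)\le15ab$. Hence $mn\le\theta(ab+mn)=\theta AB$, and
$$\mu_j=m_j^3n\le m_j\,m\cdot mn\le\theta\,\frac{m_j}m\,\mu .$$
So the conclusion of (2) holds for this branch too. ∎

We need a fractional Helly property of subtrees. The proof is a sampling argument of the kind used in [9].

**Lemma 8.** Let $H$ and $H_\sigma$, for $\sigma\in\Omega$, be nonempty connected vertex sets of a finite graph-theoretic tree. Suppose that, for independent uniform $\sigma,\sigma'$,
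$$\Pr[H_\sigma\cap H_{\sigma'}=\emptyset]\le\beta,\qquad \Pr[H_\sigma\cap H=\emptyset]\le\beta',$$
where $\beta>0$. Then some $p\in H$ satisfies $\Pr[p\notin H_\sigma]\le2\sqrt\beta+\beta'$.

*Proof.* We may assume $\beta\le1$. Root the tree, and call the vertex of a connected set nearest to the root its *top*. If two connected sets meet, then the deeper of their tops belongs to both.

Let $s=\lfloor\beta^{-1/2}\rfloor$ and draw $\sigma_0,\dots,\sigma_s$ independently. Let $p_0$ be a deepest top among $H_{\sigma_1},\dots,H_{\sigma_s}$. If $p_0\notin H_{\sigma_0}$, then either the top of $H_{\sigma_0}$ is strictly deeper than the other $s$ tops, or $H_{\sigma_0}$ misses one of the other $s$ sets. This has probability at most $1/(s+1)+s\beta\le2\sqrt\beta$. So some fixed vertex $p_0$ has $\Pr[p_0\notin H_\sigma]\le2\sqrt\beta$.

Let $p$ be the vertex of $H$ nearest to $p_0$. Every connected set that contains $p_0$ and meets $H$ also contains $p$. ∎

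**Lemma 9 (splitting lemma).** There is an absolute constant $C\geq1$ with the following property. Suppose that no leaf move lowers the cost of $T$. Let $U\neq T$ be a rearrangement of a heavy window of capacity $\mu$, and put $\delta=d(T,U)/\mu$. Then there are a balanced pivot $\tau$ and a rearrangement $\widehat U$ respecting $\tau$ such that
$$c(\widehat U)\le c(U)+C\delta^{3/2}\mu,\qquad d(T,\widehat U)\le d(T,U)+C\delta^{3/2}\mu .$$

*Proof.* We have $0<\delta\le1$. Since $U\ne T$, the contracted tree has at least four leaves. All constants hidden in $O(\cdot)$ below are absolute.

**Step 1: choosing the pivot.** Say that $\sigma,\sigma'\in\Omega$ *conflict* if $T$ and $U$ have different restrictions to the set of their entries. We claim that, for independent uniform triples,
$$\Pr[\sigma,\sigma'\text{ conflict}]\le240\,\delta. \tag{3}$$

By (F1), a conflict is witnessed by a quartet that occupies the second position of $\sigma$ and three of the other five positions. There are ten choices of those three positions. The second position ranges over $A$ leaves. The other five range over sets of sizes $m,m,B,B,A$. Since $m\le B\le A$, the four chosen positions have at least $Am^2B=\mu$ equally likely outcomes. At most $24\,d(T,U)$ of these outcomes list a quartet on which the trees differ. This proves (3).

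For $\tau\in\Omega$, let $\beta_\tau$ be the probability that a uniform $\sigma$ conflicts with $\tau$. If $\tau$ has distinct entries, let $K_\tau$ be the set of leaves $v\notin\tau$ such that $T$ and $U$ differ on $\tau\cup\{v\}$. Otherwise put $K_\tau=\emptyset$. Then $\sum_\tau|K_\tau|\le24\,d(T,U)$, so
$$\mathbb E_\tau\bigl[\beta_\tau+|K_\tau|/m\bigr]\le264\,\delta.$$
By Lemma 7, some balanced pivot $\tau$ satisfies
$$\beta_\tau+|K_\tau|/m\le32\cdot264\,\delta. \tag{4}$$

Fix this pivot and write $K=K_\tau$. The pivot meets every anchor, and inactive quartets agree in $T$ and $U$. Hence $K\subseteq P$. Let $T^-$ and $U^-$ be the restrictions of $T$ and $U$ to $V\setminus K$.

**Step 2: transferring one leaf between the trees.**

*Claim.* Let $(R,S)$ be $(T,U)$ or $(U,T)$, and let $v\in K$. One can insert $v$ into $S^-$, keeping the anchors intact, so that the resulting tree agrees with $R$

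- (i) on $\tau\cup\{v\}$, and
- (ii) on all but $O(\sqrt\delta\,\mu/m)$ of the active quartets $Q$ with $Q\cap K=\{v\}$.

To prove the claim, contract the anchors in all trees, and interpret triples through their images. Subdivide every edge of the contracted $S^-$ by a midpoint, and call the result $G$.

Call $\sigma\in\Omega$ *proper* if its entries are distinct and lie outside $K$. For proper $\sigma$, the topology of $R$ on $\sigma\cup\{v\}$ pairs $v$ with one entry $y$ of $\sigma$. Delete the median of $\sigma$ from $G$, and let $H_\sigma$ be the component containing $y$. By (F2), attaching $v$ at a midpoint reproduces the topology of $R$ on $\sigma\cup\{v\}$ exactly when that midpoint lies in $H_\sigma$. For improper $\sigma$, let $H_\sigma$ be all of $G$.

Suppose that $\sigma,\sigma'$ are proper and do not conflict. Let $Y$ be the set of their entries. Then $R|Y=S^-|Y$. The tree $R|(Y\cup\{v\})$ arises by inserting $v$ on an edge of this common restriction. That edge corresponds to a path of $S^-$, and every midpoint on the path lies in $H_\sigma\cap H_{\sigma'}$. Thus $H_\sigma$ and $H_{\sigma'}$ can be disjoint only if $\sigma$ and $\sigma'$ conflict.

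The pivot $\tau$ is proper. Apply Lemma 8 with $H=H_\tau$, using (3) and (4). It gives a vertex $p\in H_\tau$ with
$$\Pr[p\notin H_\sigma]\le2\sqrt{240\,\delta}+\beta_\tau=O(\sqrt\delta).$$
If $p$ is not a midpoint, replace it by an adjacent midpoint. No median is a midpoint, so the new vertex belongs to every $H_\sigma$ that contained $p$, including $H_\tau$.

Attach $v$ at $p$. Property (i) holds because $p\in H_\tau$. For each quartet $Q$ in (ii), the set $Q\setminus\{v\}$ can be listed as a proper triple in $\Omega$. Since $|\Omega|=\mu/m$, property (ii) follows. This proves the claim.

**Step 3: constructing the trees.** For each $v\in K$, the claim with $(R,S)=(T,U)$ chooses an edge of $U^-$. Insert all leaves of $K$ on their chosen edges, in any order where several share an edge. Call the result $\widehat U$.

This tree is a rearrangement. For $v\in K$, its restriction to $(V\setminus K)\cup\{v\}$ is the tree given by the claim. It agrees with $T$ on $\tau\cup\{v\}$ for every $v\notin\tau$: by (i) if $v\in K$, and by the definition of $K$ otherwise. By (F2), $\widehat U$ respects $\tau$.

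Next, for each $v\in K$, the claim with $(R,S)=(U,T)$ chooses an edge of $T^-$. This edge corresponds to a path in $T|(V\setminus\{v\})$. Insert $v$ on that path, keeping the anchors intact, and call the result $T_v$. Its restriction to $(V\setminus K)\cup\{v\}$ is the tree given by the claim. The tree $T_v$ is a rearrangement obtained from $T$ by one leaf move, so
$$c(T_v)\ge c(T). \tag{5}$$

**Step 4: comparing costs.** Call an active quartet $Q$ *exceptional* if either

- $|Q\cap K|\ge2$, or
- $Q\cap K=\{v\}$, and $\widehat U|Q\ne T|Q$ or $T_v|Q\ne U|Q$.

By (4) we have $|K|=O(\delta m)$. Together with (ii), this bounds the number $E$ of exceptional quartets:
$$E\le|K|^2AB+|K|\cdot O(\sqrt\delta\,\mu/m)=O(\delta^{3/2}\mu).$$

For every quartet $Q$, define
$$\Delta_Q=c_Q(\widehat U)-c_Q(U)+\sum_{v\in K\cap Q}\bigl(c_Q(T_v)-c_Q(T)\bigr).$$
Always $|\Delta_Q|\le5$. If $Q$ is inactive or misses $K$, then $\Delta_Q=0$. If $Q$ is active, is not exceptional, and has $Q\cap K=\{v\}$, then the four terms cancel and again $\Delta_Q=0$.

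Since $T_v|Q=T|Q$ whenever $v\notin Q$, summing over all quartets gives
$$c(\widehat U)-c(U)+\sum_{v\in K}\bigl(c(T_v)-c(T)\bigr)=\sum_Q\Delta_Q\le5E.$$
By (5), $c(\widehat U)\le c(U)+5E$.

Finally, on each non-exceptional quartet, $\widehat U$ agrees with $T$ or with $U$. Hence $d(T,\widehat U)\le d(T,U)+E$. ∎

## 4. Proof of Theorem 5

With $C$ from Lemma 9, set
$$D=\frac{2C}{\theta^{-1/2}-1},\qquad x_0=\Bigl(\frac{2\varepsilon}{3D}\Bigr)^2,\qquad
g(x)=\begin{cases}\varepsilon x-Dx^{3/2},&0\le x\le x_0,\\ \varepsilon x_0/3,&x\ge x_0.\end{cases}$$
The function $g$ is concave, nondecreasing and 1-Lipschitz, and $0\le g(x)\le\varepsilon x$. The choice of $D$ gives
$$\theta\,g(x/\theta)=g(x)-2Cx^{3/2}\qquad\text{for }0\le x\le\theta x_0. \tag{6}$$

Fix a positive rational $\kappa\le4\theta/(27D^2)$. By concavity,
$$\kappa\varepsilon^3\le\theta\,g(x_0)\le g(\theta x_0). \tag{7}$$

Let $T$ be $\kappa\varepsilon^3$-stable. We prove that every rearrangement $U$ of every heavy window of $T$ satisfies
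$$c(T)-c(U)\le\mu\,g(\delta),\qquad\text{where }\delta=d(T,U)/\mu. \tag{8}$$
The proof is by induction on the capacity $\mu$, which is a positive integer.

If $\delta=0$, both sides vanish. If $\delta\ge\theta x_0$, then (8) follows from stability and (7).

Suppose that $0<\delta<\theta x_0$. Apply Lemma 9 and then Lemma 6. We obtain heavy children with rearrangements $U_j$. Writing $d_j=d(T,U_j)$, we have
$$\sum_j\mu_j\le\theta\mu,\qquad\sum_jd_j\le(\delta+C\delta^{3/2})\mu.$$
Each child has smaller capacity than the parent, so the induction hypothesis applies to it. Therefore
$$
\begin{aligned}
c(T)-c(U)&\le C\delta^{3/2}\mu+\sum_j\mu_j\,g(d_j/\mu_j)\\
&\le C\delta^{3/2}\mu+\theta\mu\;g\!\left(\frac{\delta+C\delta^{3/2}}{\theta}\right)\\
&\le2C\delta^{3/2}\mu+\theta\mu\,g(\delta/\theta)\\
&=\mu\,g(\delta).
\end{aligned}
$$
The second line uses monotonicity and Jensen's inequality, with weights $\mu_j/(\theta\mu)$ and any remaining weight placed at $0$. The third line uses the Lipschitz bound, and the last is (6). This proves (8).

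The window $(\emptyset,V,\emptyset)$ is heavy, and every tree is a rearrangement of it. So (8) and $g(x)\le\varepsilon x$ give $c(T)-c(U)\le\varepsilon d(T,U)$ for all $U$. ∎

## 5. Optimizing one window

Additive approximation of dense constraint problems is well known. We include a short proof, following the spectral approach of [7, 8], to obtain a deterministic time bound with explicit dependence on the alphabet size.

**Lemma 10.** Given rational functions $f_i:[q]^4\to[0,1]$ for $i\in[m]^4$, define
$$F(x)=m^{-4}\sum_if_i(x_{i_1},x_{i_2},x_{i_3},x_{i_4}),\qquad x\in[q]^m.$$
For $\alpha\in(0,1]$, one can find $x$ with $F(x)\le\min F+\alpha$ deterministically, in time $2^{\mathrm{poly}(q/\alpha)}$ times a polynomial in the input size.

*Proof.* Put $\xi=\alpha/25$ and $r=\lceil q^4/\xi^2\rceil$. If $m<r/\xi$, try all assignments.

Otherwise let $\mathcal X\subset\mathbb R^{mq}$ be the set of nonnegative $m\times q$ arrays whose rows sum to 1. Its integral points are the assignments. Every $X\in\mathcal X$ has $\|X\|_1=m$ and $\|X\|_2\le\sqrt m$.

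Extend $F$ to $\mathcal X$ as $F(X)=m^{-4}L(X,X,X,X)$, where $L$ is a four-linear form with coefficients in $[0,1]$. By averaging over permutations of the arguments, we may take $L$ symmetric. View $L$ as an $mq\times(mq)^3$ matrix. Its Frobenius norm is at most $m^2q^2$, so at most $r$ of its singular values exceed $\xi m^2$. Let $u_1,\dots,u_s$, with $s\le r$, be corresponding orthonormal left singular vectors.

The vector $(\langle u_j,X\rangle)_{j\le s}$ lies in $[-\sqrt m,\sqrt m]^s$. Cover this cube by $2^{\mathrm{poly}(q/\alpha)}$ boxes of side $\xi\sqrt m/(q^2r)$. If $X,Y\in\mathcal X$ map to the same box, then
$$\|L^{\mathsf T}(X-Y)\|_2\le m^2q^2\cdot\frac{\xi\sqrt m}{q^2}+\xi m^2\cdot2\sqrt m=3\xi m^{5/2}.$$
Changing the four arguments of $L$ one at a time now gives $|F(X)-F(Y)|\le12\xi$.

For each box, use linear programming to find a vertex of the polytope of points of $\mathcal X$ that map into the box, if this polytope is nonempty. A vertex has at most $m+s$ nonzero coordinates, and hence at most $r$ fractional rows. Round those rows arbitrarily. This changes the point by at most $2r$ in $\ell_1$, and changes $F$ by at most $8r/m\le8\xi$.

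Return the best assignment found. The box containing the image of an optimal assignment yields an error of at most $20\xi$. The remaining slack of $5\xi$ allows the singular value decomposition and the box boundaries to be computed to inverse-polynomial precision. ∎

**Proof of Lemma 4.** We use a decomposition into bins, as in [12]. Let $t=\lceil4/\eta\rceil$. If $m<t$, try all rearrangements. Assume from now on that $m\ge t$. We count only active quartets, since the others contribute a constant.

A *template* $\Theta$ is a tree whose leaves are the contracted anchors and labels $1,\dots,q$, where $4\le q\le4t+9$. There are $2^{O(t\log t)}$ templates.

An assignment $x:P\to[q]$ gives a rearrangement $U_{\Theta,x}$: restore the anchors, replace each label by an arbitrary rooted binary tree on the leaves assigned to it, and delete unused labels.

Define $F_\Theta(x)$ as a sum over active quartets $Q$. If two leaves of $Q\cap P$ have the same label, the term is 1. Otherwise the term is $c_Q(U_{\Theta,x})$. Each term depends only on $\Theta$ and the labels on $Q\cap P$. Moreover, $F_\Theta(x)$ is at least the cost of $U_{\Theta,x}$.

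*Some template and assignment are nearly optimal.* Let $U$ be an optimal rearrangement, contracted and rooted at an internal vertex. Repeatedly choose a lowest vertex with more than $m/t$ remaining leaves of $P$ below it, mark it, and discard its subtree. This marks fewer than $t$ vertices, all internal.

In the full tree $U$, also mark the neighbours of the anchor leaves. Then close the marked set under lowest common ancestors. At most $2(t+2)$ vertices are now marked.

Deleting the marked vertices leaves at most $4t+9$ components. Each has at most $m/t$ leaves of $P$. Each is joined to the rest of the tree by at most two edges, by closure under lowest common ancestors. Each anchor leaf is a component by itself.

Let $x$ label the leaves of $P$ by their components. Let $\Theta$ be the restriction of $U$ to the anchor leaves and one representative of each label.

If three leaves lie outside a component, then two of them lie beyond the same edge leaving it. Their median therefore lies outside the component. By (F2), all leaves of the component form the same topology with these three. Replacing leaves by representatives one at a time, we see that $U$ and $U_{\Theta,x}$ agree on every active quartet with no repeated label.

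At most $m^2/(2t)$ pairs share a label, and each pair lies in at most $AB$ active quartets. Hence $F_\Theta(x)$ exceeds the cost of $U$ by at most $\mu/(2t)\le\eta\mu/2$.

*Minimizing $F_\Theta$.* Identify $P$ with $[m]$. For $J\subseteq P$, let $F_J$ be the sum of the terms with $Q\cap P=J$. For $|J|=2,3,4$ there are respectively $ab$, $a+b$ and $1$ such terms. So (1) gives $0\le F_J\le\mu/m^{|J|}$.

For $i\in[m]^4$, let $f_i$ be the sum of $m^{|J|}F_J/(3\mu)$ over those $J$ whose increasing listing is a prefix of $i$. There are at most three such $J$, so $0\le f_i\le1$. Also $m^{-4}\sum_if_i=F_\Theta/(3\mu)$.

Lemma 10 with $\alpha=\eta/6$ thus minimizes $F_\Theta$ to within $\eta\mu/2$. Do this for every template and return the cheapest resulting tree. ∎

This completes the proof of Theorem 2.

## 6. Proof of Theorem 1

**Quartets.** Suppose each quartet $Q$ carries a probability distribution $p_Q$ on its three topologies, and put $c_Q(T)=1-p_Q(T|Q)$. Point masses give MQI. The frequencies of the topologies among the input trees give the median objective, divided by the number of trees.

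If $T|Q\ne U|Q$, then $c_Q(T)+c_Q(U)\ge1$. Hence $d(T,U)\le c(T)+c(U)$. Apply Theorem 2 with $\varepsilon/3$, and take $U$ optimal. Then
$$c(T)\le\frac{1+\varepsilon/3}{1-\varepsilon/3}\,c(U)\le(1+\varepsilon)\,c(U).$$

**Triplets.** Let $S$ be a set of $s\ge3$ labels. Suppose each three-element set $J\subseteq S$ carries a distribution $p_J$ on its rooted topologies. We minimize $\rho(R)=\sum_J(1-p_J(R|J))$ over rooted binary trees $R$ on $S$. As above, this covers both triplet problems.

Add an anchor $W$ of $s$ new leaves, carrying a fixed rooted binary tree. Let $R^+$ be the tree obtained by joining its root to the root of $R$ by an edge. Define quartet costs on $S\cup W$ as follows.

- If $|Q\cap W|\ge2$, the topology shared by all trees $R^+$ costs 0, and the other two cost 1.
- If $Q=\{x,y,z,w\}$ and $Q\cap W=\{w\}$, then $xy|zw$ costs $1-p_{\{x,y,z\}}(xy|z)$.
- If $Q\subseteq S$, all three topologies cost 0.

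Then $c(R^+)=s\rho(R)$. Conversely, a tree $T$ on $S\cup W$ and a leaf $w\in W$ give a rooted tree $R_w$ on $S$, by using $w$ to root $T|(S\cup\{w\})$. These trees satisfy $\sum_{w\in W}\rho(R_w)\le c(T)$.

Let $R_*$ be optimal and put $U=R_*^+$. Among the quartets on which $T$ and $U$ differ, let $d_0$ count those inside $S$, and let $d_1$ count those meeting $W$. As in the quartet case, $d_1\le c(T)+c(U)$.

Consider a differing quartet $Q\subseteq S$ and a leaf $w\in W$. By (F1), some differing quartet consists of $w$ and three leaves of $Q$. Each quartet of this form arises from at most $s-3$ pairs $(Q,w)$. Thus $sd_0\le(s-3)d_1$, and so
$$d(T,U)\le2\bigl(c(T)+c(U)\bigr).$$

Theorem 2 with $\varepsilon/6$ therefore yields a tree $T$ with $c(T)\le(1+\varepsilon)s\rho(R_*)$. The best of the trees $R_w$ is a $(1+\varepsilon)$-approximation. ∎

## 7. Proof of Proposition 3

Here we use the two anchors from [15] as a hardness gadget.

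In correlation clustering, every pair of an $s$-element set $S$ is labelled $+$ or $-$. The cost of a partition is the number of $+$ pairs it separates plus the number of $-$ pairs it keeps together. Minimizing this cost is APX-hard [5]. Instances of optimum 0 are easy to recognize, so assume the optimum is $k\ge1$.

Add sets $W$ and $Z$ of $h=s^5$ leaves each. For a partition $\pi$ of $S$, build a tree $T_\pi$ by joining a central vertex to the centres of stars on $W$, on $Z$, and on each part of $\pi$. Suppress vertices of degree two. Prescribe topologies as follows.

- A quartet with at least two leaves in $W$, or at least two in $Z$, gets the topology that it has in every $T_\pi$.
- A quartet $\{w,z,x,y\}$ with $w\in W$, $z\in Z$ and $x,y\in S$ gets $wz|xy$ if $xy$ is a $+$ pair, and the star otherwise.
- The remaining quartets get arbitrary topologies. There are at most $2hs^3+s^4\le3h^2/s^2$ of them.

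For an optimal partition $\pi$, the tree $T_\pi$ violates at most $h^2(k+3/s^2)$ prescriptions.

Conversely, take any tree $T$, not necessarily binary, and a pair $(w,z)\in W\times Z$. Delete the vertices of the path from $w$ to $z$, and partition $S$ by the resulting components. Two leaves $x,y$ share a part exactly when $T$ induces $wz|xy$. So each pair counted in the cost of this partition gives a violated quartet $\{w,z,x,y\}$.

The best of these $h^2$ partitions therefore costs at most $h^{-2}$ times the number of violations of $T$. A $(1+\varepsilon)$-approximate tree thus yields a partition of cost at most $(1+\varepsilon)(1+3/s^2)k$. Instances with bounded $s$ can be solved exactly, so an approximation scheme for this version of MQI would give one for correlation clustering. ∎
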